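\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\DD}{\mathbf{D}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\GG}{\mathcal{G}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\KK}{\mathcal{K}}
\newcommand{\TT}{\mathcal{T}}
\newcommand{\BB}{\mathcal{B}}
\newcommand{\Mbar}{\overline{M}}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Bl}{Bl}
\DeclareMathOperator{\For}{For}

\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]
\theoremstyle{plain}
\newtheorem{thm}[defn]{Theorem}
\newtheorem{lemma}[defn]{Lemma}
\newtheorem{prop}[defn]{Proposition}
\newtheorem{cor}[defn]{Corollary}
\theoremstyle{remark}
\newtheorem{rmk}[defn]{Remark}
\newtheorem{exam}[defn]{Example}
\numberwithin{equation}{section}

\begin{document}

\title[A strong exceptional collection for wonderful models]{A strong exceptional collection for $\Mbar_{0,n}$ and for supersolvable wonderful models}
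\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the moduli space $\Mbar_{0,n}$ of stable pointed rational curves has, for every $n$, a full strong exceptional collection of globally generated vector bundles. The same holds for the minimal and the maximal wonderful model of any irreducible supersolvable hyperplane arrangement, and for the toric wonderful models associated with chordal graphs. The collection is assembled along a sequence of blowups, as one does for monomial bases of cohomology, and in type $A$ its members are labelled by admissible forests.
\end{abstract}

\maketitle

\section{Introduction}
Let $X$ be a smooth projective complex variety and let $\DD(X)$ be its bounded derived category of coherent sheaves. An object $V$ of $\DD(X)$ is \emph{exceptional} if $\Ext^p(V,V)$ is $\CC$ for $p=0$ and vanishes otherwise.

\begin{defn}
A sequence $(V_1,\dots,V_r)$ of exceptional objects is an \emph{exceptional collection} if $\Ext^p(V_j,V_i)=0$ for all $p$ whenever $j>i$. It is \emph{full} if it generates $\DD(X)$, and \emph{strong} if $\Ext^p(V_i,V_j)=0$ for all $i,j$ and all $p\neq0$. We call it \emph{positive} if it is full and strong, every $V_i$ is a globally generated vector bundle, and $V_1=\OO_X$.
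\end{defn}

A full strong collection identifies $\DD(X)$ with the derived category of representations of a finite acyclic quiver with relations~\cite{Bo}. A collection that is only full yields a differential graded algebra instead.

In~\cite{MS} Manin and Smirnov construct full exceptional collections on $\Mbar_{0,n}$, with the aim of describing its derived category by quivers. Their collections contain torsion sheaves. They replace these by vector bundles under an extra hypothesis, and apply this to $n=6$. The $S_n$-equivariant collection of Castravet and Tevelev~\cite{CT} also uses torsion sheaves and complexes. To our knowledge it has remained open whether $\Mbar_{0,n}$ has, for all $n$, a full strong exceptional collection, or a full exceptional collection of vector bundles.

In this paper we answer both questions: \emph{$\Mbar_{0,n}$ has a positive collection for every $n\geq3$} (Corollary~\ref{cor:M0n}). This is a case of our main result, Theorem~\ref{thm:main}, which gives a positive collection on the wonderful model of every supersolvable building set.

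The plan of the proof has parallels in the work of Gaiffi, Papini and Siconolfi~\cite{GPS} on the cohomology of toric wonderful models. They build a basis along a sequence of blowups whose centres are smaller models of the same kind, and the basis used on each stratum can be chosen freely. In type $A$ they also change the order of the blowups, and compare the two resulting bases by cutting a forest along the path from its last leaf to the root. We work with collections instead of bases. We reorder the blowups so that the model becomes a family of trees of rational curves over a smaller model; the exceptional divisors through a point then correspond to a path to the root. We use the freedom of choice on each centre to remove the higher Ext groups.

Positivity is what makes the induction close. If a centre carries the dual of a positive collection, one mutation through a line bundle on it removes all the higher Ext groups towards the later centres. This step destroys global generation. We recover it by means of a copy of the derived category of the base which has been kept aside.

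\subsection{Some history of exceptional collections on wonderful models}
Wonderful models of subspace arrangements were introduced by De~Concini and Procesi~\cite{DP}. Li~\cite{Li} extended the construction to arrangements of subvarieties, and De~Concini and Gaiffi~\cite{DG} applied it to toric arrangements. Monomial bases of the cohomology were found in~\cite{Yu,Ga} in the linear case and in~\cite{GPS} in the toric case. Supersolvable building sets were studied by Coron~\cite{Co}, in a lattice-theoretic form, in connection with the Koszul property.

Orlov's theorem on blowups~\cite{Or}, applied to the constructions of Keel~\cite{Ke} or Kapranov~\cite{Ka}, gives full exceptional collections on $\Mbar_{0,n}$. Another approach, through variation of GIT quotients, is in~\cite{BFK}. Strong collections are known on some related spaces. Castravet and Tevelev~\cite{CT} found one on the symmetric quotient of an odd number of points on $\PP^1$. Sanchez~\cite{Sa} found strong collections of line bundles on permutohedral and stellahedral varieties, which are toric; for those varieties his result is more precise than ours.

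Two of our tools come from earlier work. Twisting a block of a collection by a sufficiently ample line bundle is the method used for projective bundles and locally trivial fibrations, see~\cite{CDM}. Universal extensions were used by Hille and Perling~\cite{HP2} to construct tilting bundles on all rational surfaces; the summands obtained there need not be exceptional. The same authors~\cite{HP1} obtained strong collections on surfaces reached from a Hirzebruch surface by at most two rounds of blowups. In our setting the number of rounds is unbounded and the centres have arbitrary dimension.

\subsection{Structure of this paper}
In Section~\ref{sec:models} we recall wonderful models and show that a supersolvable model is obtained from a $\PP^1$-bundle over a smaller one by blowing up sections over boundary divisors. In Section~\ref{sec:sod} we decompose the derived category of such a tower and compute how its pieces are glued. Section~\ref{sec:main} contains the main theorem. The space $\Mbar_{0,5}$ serves as a running example in these three sections. In Section~\ref{sec:typeA} we turn to type $A$: we label the collection on $\Mbar_{0,n}$ by admissible forests and we treat the toric models of chordal graphs.

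\section{Brief description of supersolvable models}\label{sec:models}
Let $U\neq0$ be a finite-dimensional complex vector space, viewed as the space of linear forms on $\PP(U^*)$. A nonzero subspace $F\subseteq U$ defines a linear projection $p_F\colon\PP(U^*)\dashrightarrow\PP(F^*)$, which is regular outside the zero locus of $F$.

\begin{defn}
A finite set $\GG$ of nonzero subspaces of $U$, with $U\in\GG$, is a \emph{building set} if every sum $X$ of elements of $\GG$ is the direct sum of the maximal elements of $\GG$ contained in $X$. These are the \emph{factors} of $X$. The \emph{wonderful model} $Y_\GG$ is the closure of the image of $(p_F)_{F\in\GG}$ in $\prod_{F\in\GG}\PP(F^*)$.
\end{defn}

We keep the name $p_F$ for the morphism $Y_\GG\to\PP(F^*)$. The one-dimensional elements of $\GG$ have no effect on $Y_\GG$. If $F,G\in\GG$ and $F+G\notin\GG$, then $F$ and $G$ are the factors of $F+G$. For $G\in\GG\setminus\{U\}$ we put
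\[
\GG|_G=\{F\in\GG\mid F\subseteq G\},\qquad \GG/G=\{(F+G)/G\mid F\in\GG,\ F\not\subseteq G\}.
\]

\begin{thm}[{see \cite[Sections 3 and 4]{DP} and \cite[Theorems 1.2 and 1.3]{Li}}]\label{thm:DP}
Let $\GG$ be a building set.
\begin{enumerate}
\item The variety $Y_\GG$ is smooth. Its boundary is a simple normal crossings divisor with irreducible components $D_G$, for $G\in\GG\setminus\{U\}$.
\item The sets $\GG|_G$ and $\GG/G$ are building and $D_G\cong Y_{\GG|_G}\times Y_{\GG/G}$. On $D_G$, the map $p_K$ is the map $p_K$ of the first factor if $K\subseteq G$. Otherwise it is the map $p_{(K+G)/G}$ of the second factor, followed by the linear embedding of $\PP(((K+G)/G)^*)$ in $\PP(K^*)$.
\item List $\GG$ as $U,G_1,G_2,\dots$ so that every initial segment is building. Then the model of $\{U,G_1,\dots,G_k\}$ is the blowup of the model of $\{U,G_1,\dots,G_{k-1}\}$ along a smooth centre, with exceptional divisor $D_{G_k}$.
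\end{enumerate}
\end{thm}

\begin{defn}\label{def:ss}
A building set $\GG$ is \emph{supersolvable} if there is a complete flag $0=M_0\subset M_1\subset\dots\subset M_d=U$ such that, for all $F,G\in\GG$ and all $i\geq1$:
\begin{enumerate}
\item[(S1)] $F\cap M_i\in\GG\cup\{0\}$;
\item[(S2)] if $F$ and $G$ are contained in $M_i$ and neither is contained in $M_{i-1}$, then $F+G\in\GG$.
\end{enumerate}
\end{defn}

Taking $F=U$ in (S1) shows that $M_i\in\GG$ for $i\geq1$.

\begin{exam}\label{ex:run}
Write $[n]=\{1,\dots,n\}$. For $I\subseteq[n]$ let $B_I$ be the span of the forms $x_i-x_j$ with $i,j\in I$. The set $\BB_n=\{B_I\mid |I|\geq2\}$ is the minimal building set of type $A_{n-1}$, and $Y_{\BB_n}\cong\Mbar_{0,n+1}$ (see~\cite{DP,Ka}). It is supersolvable for the flag $M_i=B_{[i+1]}$, because $B_I\cap B_{[k]}=B_{I\cap[k]}$, and $B_I+B_J=B_{I\cup J}$ when $I$ and $J$ meet. For $n=4$ the model is $\Mbar_{0,5}$, the blowup of $\PP^2$ at four points.
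\end{exam}

An essential hyperplane arrangement is a finite set of lines spanning $U$, and its \emph{flats} are the sums of these lines. It is supersolvable if there is a complete flag of flats $M_i$ such that $F\cap M_i$ is a flat for every flat $F$. The nonzero flats form the \emph{maximal} building set. If the arrangement is irreducible, the irreducible flats form the \emph{minimal} one.

\begin{lemma}\label{lem:arr}
The maximal building set of a supersolvable arrangement is supersolvable. If the arrangement is irreducible, so is the minimal one.
\end{lemma}
\begin{proof}
The first claim is clear. For the second, note that two distinct lines $a,b$ of the arrangement in $M_i$, not in $M_{i-1}$, determine a third line $(a+b)\cap M_{i-1}$ of the arrangement. Hence $a+b$ is irreducible. Irreducible flats with nonzero intersection have irreducible sum, and (S2) follows.

For (S1), by descending induction it suffices to take an irreducible flat $F\subseteq M_i$, not in $M_{i-1}$, and to show that $G=F\cap M_{i-1}$ is irreducible or zero. Choose generators $a_1,\dots,a_k$, congruent modulo $G$, for the lines of the arrangement that lie in $F$ but not in $G$. Their differences span lines of the arrangement. The relations $(a_s-a_t)+(a_t-a_u)=a_s-a_u$ show that these lines all lie in one irreducible component $G'$ of $G$; if $k=1$ we put $G'=0$. Let $G''$ be the sum of the other components. Every line of the arrangement in $F$ lies in a summand of $F=(G'+\CC a_1)\oplus G''$, so $G''=0$.
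\end{proof}

\begin{lemma}\label{lem:minors}
If $\GG$ is supersolvable and $G\in\GG\setminus\{U\}$, then $\GG|_G$ and $\GG/G$ are supersolvable.
\end{lemma}
\begin{proof}
For $\GG|_G$ use the flag $G\cap M_i$, with repetitions deleted. For $\GG/G$ use the flag $\overline{M_i}$, where a bar denotes the image in $U/G$. We claim that every element of $\GG/G$ has the form $\overline F$, with $F\in\GG$ and
\begin{equation}\label{eq:bar}
\overline F\cap\overline{M_i}=\overline{F\cap M_i}\qquad\text{for all }i.
\end{equation}
If $F+G\in\GG$, replace $F$ by $F+G$; then \eqref{eq:bar} is the modular law. Otherwise $F$ and $G$ are the factors of $F\oplus G$. Suppose $f+g\in M_i$ with $f\in F$ and $g\in G$, and let $k$ be minimal such that $f,g\in M_k$. If $k>i$, then neither $f$ nor $g$ is in $M_{k-1}$. By (S1) and (S2), $(F\cap M_k)+(G\cap M_k)$ is then an element of $\GG$ contained in $F\oplus G$ but in neither factor, which is impossible. So $f\in M_i$, and \eqref{eq:bar} follows.

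Equation \eqref{eq:bar} gives (S1) for $\GG/G$. It also shows that an element of $\GG/G$ contained in $\overline{M_i}$ but not in $\overline{M_{i-1}}$ is the image of an element of $\GG$ contained in $M_i$ but not in $M_{i-1}$. This gives (S2).
\end{proof}

We now describe the shape that a supersolvable model takes when its blowups are reordered.

\begin{defn}\label{def:tower}
Let $Y$ be a smooth projective variety with a simple normal crossings divisor. A \emph{tree tower} over $Y$ is a sequence
\[
C=C_m\to C_{m-1}\to\dots\to C_0\to Y,
\]
where $C_0$ is a $\PP^1$-bundle with a section $\sigma$ and $C_\alpha=\Bl_{Z_\alpha}C_{\alpha-1}$. Write $E_\alpha$ for the full preimage of $Z_\alpha$ in any later term, and $\sigma$ also for the preimage of $\sigma$. We require:
\begin{enumerate}
\item[(T1)] $Z_\alpha$ maps isomorphically onto an irreducible component $D_\alpha$ of the given divisor;
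\item[(T2)] $Z_\alpha\cap\sigma=\emptyset$;
\item[(T3)] if $\gamma<\alpha$ and $D_\gamma=D_\alpha$, then $Z_\alpha\cap E_\gamma=\emptyset$.
\end{enumerate}
\end{defn}

\begin{prop}\label{prop:tower}
Let $\GG$ be supersolvable with $d=\dim U\geq2$. Put $M=M_{d-1}$ and $\GG'=\GG|_M$. Then $Y_\GG$ is the top of a tree tower over $Y_{\GG'}$, with respect to the boundary of $Y_{\GG'}$.
\end{prop}
\begin{proof}
Let $F_1,\dots,F_m$ be the elements of $\GG$ not contained in $M$, other than $U$ and the lines, listed by non-increasing dimension. Put $\HH_\alpha=\GG'\cup\{U,F_1,\dots,F_\alpha\}$.

Let $X$ be a sum of elements of $\HH_\alpha$. Each $\GG$-factor of $X$ is itself a sum of such elements. So it lies in $M$, or it contains one of $U,F_1,\dots,F_\alpha$, and in both cases it belongs to $\HH_\alpha$. Hence $\HH_\alpha$ is building. The same argument applies to $U$ together with any initial segment of $\GG'$ listed by non-increasing dimension. Put $C_\alpha=Y_{\HH_\alpha}$, so that $C_m=Y_\GG$. By Theorem~\ref{thm:DP}(3), $C_\alpha$ is the blowup of $C_{\alpha-1}$ along a smooth centre $Z_\alpha$, which is the image of $D_{F_\alpha}$.

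Let $o\in\PP(U^*)$ be the point where $M$ vanishes. Then $C_0$ is the pullback along $p_M\colon Y_{\GG'}\to\PP(M^*)$ of the $\PP^1$-bundle $\Bl_o\PP(U^*)\to\PP(M^*)$. We take $\sigma=p_U^{-1}(o)$.

Fix $F=F_\alpha$ and put $G=F\cap M$. By (S1), $G\in\GG'\setminus\{M\}$. We have $\HH_\alpha|_F=\GG'|_G\cup\{F\}$, so the first factor of $D_F\subset C_\alpha$ is a $\PP^1$-bundle over $Y_{\GG'|_G}$, as in the previous paragraph. Moreover, the isomorphism $M/G\cong U/F$ identifies $\GG'/G$ with $\HH_\alpha/F$. Indeed, if $K\in\HH_\alpha$ is not contained in $M$, then $K+F\in\GG$ by (S2), and $K$ has the same image in $U/F$ as $(K+F)\cap M\in\GG'$. Therefore $D_F$ is a $\PP^1$-bundle over
\[
Y_{\GG'|_G}\times Y_{\GG'/G}=D_G\subset Y_{\GG'}.
\]
By Theorem~\ref{thm:DP}(2), the bundle projection is the restriction of $C_\alpha\to Y_{\GG'}$, and every $p_K$ with $K\in\HH_{\alpha-1}$ factors through it. So $D_F\to C_{\alpha-1}$ factors through a section of $C_{\alpha-1}\to Y_{\GG'}$ over $D_G$. This proves (T1), with $D_\alpha=D_G$.

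Theorem~\ref{thm:DP}(2) also shows that, if $K\in\HH_{\alpha-1}$ contains $F$, then $p_K(Z_\alpha)$ lies in the zero locus of $F$ in $\PP(K^*)$. For $K=U$ this gives (T2), since $F+M=U$. Finally let $\gamma<\alpha$ and $F_\gamma\cap M=G$. Then $K=F_\gamma+F$ is in $\GG$ by (S2) and is strictly larger than $F_\gamma$, so $K\in\HH_{\gamma-1}$. The map $p_K$ sends $E_\gamma$ and $Z_\alpha$ into the zero loci of $F_\gamma$ and $F$, which are disjoint in $\PP(K^*)$. This proves (T3).
\end{proof}

\begin{exam}[Example~\ref{ex:run}, continued]
For $\GG=\BB_{n+1}$ the $F_\alpha$ are the spaces $B_{S\cup\{n+1\}}$, with $S\subset[n]$ and $2\leq|S|\leq n-1$. The corresponding $D_\alpha$ is $\Mbar_{0,|S|+1}\times\Mbar_{0,n-|S|+2}$, and the tower is a variant of Keel's~\cite{Ke}. For $\Mbar_{0,5}$ the base is $\PP^1$, $C_0$ is $\PP^2$ blown up at one point, $\sigma$ is the exceptional curve, and $Z_1,Z_2,Z_3$ are points in distinct fibres.
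\end{exam}

\section{Decomposition of the derived category}\label{sec:sod}
Fix a tree tower and let $\pi\colon C\to Y$ be its projection. For $\alpha\geq1$ let $j_\alpha\colon E_\alpha\to C$ be the inclusion, let $\pi_\alpha\colon E_\alpha\to D_\alpha$ be the projection, and put $\Lambda_\alpha=\OO_C(E_\alpha)|_{E_\alpha}$. It is convenient to set
\[
D_0=Y,\qquad E_0=C,\qquad \pi_0=\pi,\qquad \Lambda_0=\OO_C(-\sigma).
\]
A \emph{tree} is a connected projective nodal curve of arithmetic genus zero.

\begin{lemma}\label{lem:geom}
\leavevmode
\begin{enumerate}
\item Each $\pi_\alpha$, $\alpha\geq0$, is flat and its fibres are trees.
\item The fibre of $\pi$ over $y$ has exactly one irreducible component $R_\alpha$ for each $\alpha\geq0$ with $y\in D_\alpha$. This component lies in $E_\alpha$, and $\Lambda_\alpha$ has degree $-1$ on it.
\item For $1\leq\alpha<\beta$ there is a union $D_{\alpha\beta}$ of connected components of $D_\alpha\cap D_\beta$, empty if $D_\alpha=D_\beta$, such that $E_\alpha\cap E_\beta=\pi_\beta^{-1}(D_{\alpha\beta})$ as schemes.
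\end{enumerate}
\end{lemma}
\begin{proof}
Suppose that $Z_\gamma$ lies in the smooth locus of $C_{\gamma-1}\to Y$. By (T1) it is locally given by $x=t=0$, where $x$ is a fibre coordinate and $t$ is an equation of $D_\gamma$. The blowup then attaches one copy of $\PP^1$ to each fibre over $D_\gamma$. Near the new node the projection has the form $t=uv$, the other coordinates being pulled back from $Y$, and $E_\gamma=\{u=0\}$. Near its other points $E_\gamma$ coincides with the pullback of $D_\gamma$. Later blowups preserve this description, provided that their centres avoid the nodes.

They do, by induction. At a node created in step $\gamma$, the image of the differential of the projection is the tangent space of $D_\gamma$. If $Z_\alpha$ passed through this node, then by (T1) the divisors $D_\alpha$ and $D_\gamma$ would be tangent, hence equal. The node lies on $E_\gamma$, so this contradicts (T3).

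Thus the fibres of $\pi$ are trees with the components listed in (2). For $\alpha\geq1$, the fibre of $\pi_\alpha$ is the subtree formed by $R_\alpha$ and everything attached to it later. Each $E_\alpha$ is Cohen--Macaulay and has equidimensional fibres over the smooth variety $D_\alpha$, so $\pi_\alpha$ is flat. The degree of $\Lambda_\alpha$ on $R_\alpha$ can be computed in $C_\alpha$, where it is $-1$.

For (3), put $D_{\alpha\beta}=Z_\beta\cap E_\alpha\subset Z_\beta\cong D_\beta$. It is empty if $D_\alpha=D_\beta$, by (T3). Otherwise, since $Z_\beta$ avoids the nodes, it is an open and closed subscheme of $D_\alpha\cap D_\beta$.
\end{proof}

We write $\langle\TT_1,\dots,\TT_k\rangle$ for a semiorthogonal decomposition, with no nonzero morphisms from right to left. We use Orlov's theorem in the following form.

\begin{thm}[\cite{Or}]\label{thm:orlov}
All varieties below are smooth and projective.
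\begin{enumerate}
\item If $q\colon P\to Y$ is a $\PP^1$-bundle with a section $\sigma$, then $Lq^*$ is fully faithful and $\DD(P)=\langle Lq^*\DD(Y),Lq^*\DD(Y)\otimes\OO(\sigma)\rangle$.
\item Let $\rho\colon\widetilde X\to X$ be the blowup along $Z$ of codimension two, with exceptional divisor $j\colon E\to\widetilde X$ and projection $q\colon E\to Z$. Then $L\rho^*$ and $j_*q^*$ are fully faithful and $\DD(\widetilde X)=\langle L\rho^*\DD(X),j_*q^*\DD(Z)\rangle$.
\end{enumerate}
\end{thm}

Define functors $\Phi_\alpha\colon\DD(D_\alpha)\to\DD(C)$ by
\[
\Phi_0T=\pi^*T\otimes\OO(\sigma),\qquad \Phi_\alpha T=j_{\alpha*}\pi_\alpha^*T[-1]\quad(\alpha\geq1).
\]
For $\alpha\geq1$ the right adjoint of $j_{\alpha*}$ is $Lj_\alpha^*(-)\otimes\Lambda_\alpha[-1]$. So for every $\alpha\geq0$ the right adjoint of $\Phi_\alpha$ is
\[
\Psi_\alpha W=R\pi_{\alpha*}\big(W|_{E_\alpha}\otimes\Lambda_\alpha\big),
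\]
where the restriction is derived. By a \emph{sheaf} we mean an object concentrated in degree zero, possibly the zero object.

\begin{prop}\label{prop:sod}
The functors $\pi^*$ and $\Phi_\alpha$ are fully faithful, and
\begin{equation}\label{eq:sod}
\DD(C)=\big\langle\pi^*\DD(Y),\ \Phi_0\DD(D_0),\ \Phi_1\DD(D_1),\ \dots,\ \Phi_m\DD(D_m)\big\rangle.
\end{equation}
In particular $\Psi_\alpha\Phi_\alpha\cong\mathrm{id}$, and $\Psi_\beta\Phi_\alpha=0$ for $\alpha<\beta$. If $\alpha<\beta$ and $T$ is a vector bundle on $D_\beta$, then $\Psi_\alpha\Phi_\beta T[1]$ is a sheaf.
\end{prop}
\begin{proof}
Apply Theorem~\ref{thm:orlov} at each step of the tower and pull back to $C$. The pullback of the exceptional divisor of $C_\alpha$ is the Cartier divisor $E_\alpha$, so base change gives the functors $\Phi_\alpha$ up to shift, and \eqref{eq:sod} follows.

For the last claim, recall from Lemma~\ref{lem:geom}(1) that $\pi_\beta$ is a flat family of trees. Hence $R\pi_{\beta*}\pi_\beta^*$ is the identity. As $\sigma$ does not meet $E_\beta$, the object $\Psi_0\Phi_\beta T[1]$ is the sheaf $T$ extended by zero to $Y$. Now let $\alpha\geq1$. By Lemma~\ref{lem:geom}(3) the Cartier divisors $E_\alpha$ and $E_\beta$ have no common component, so they are Tor-independent. The same lemma gives $\OO(E_\alpha)|_{E_\beta}=\pi_\beta^*\OO_{D_\beta}(D_{\alpha\beta})$. Therefore $\Psi_\alpha\Phi_\beta T[1]$ is the sheaf $T(D_{\alpha\beta})|_{D_{\alpha\beta}}$ extended by zero to $D_\alpha$.
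\end{proof}

\begin{exam}[Example~\ref{ex:run}, continued]
For $\Mbar_{0,5}$, the decomposition consists of two copies of $\DD(\PP^1)$ and the three mutually orthogonal objects $\OO_{E_\alpha}[-1]$. Nonempty sets $D_{\alpha\beta}$ first appear for $\Mbar_{0,6}$, for instance with $F_\alpha=B_{\{1,2,3,5\}}$ and $F_\beta=B_{\{1,2,5\}}$.
\end{exam}

\section{Main theorem}\label{sec:main}
We keep the notation of Section~\ref{sec:sod}, and put
\[
\TT_\alpha=\langle\Phi_\alpha\DD(D_\alpha),\dots,\Phi_m\DD(D_m)\rangle,\qquad \TT_{m+1}=0.
\]
We first construct a strong collection in $\TT_0$.

We need the standard properties of mutations~\cite{Bo}. Suppose that $P,W_1,\dots,W_s$ are consecutive members of an exceptional collection, and let $W_j'$ be the cone of the evaluation map $\bigoplus_p\Ext^p(P,W_j)\otimes P[-p]\to W_j$. Replacing these members by $W_1',\dots,W_s',P$ gives an exceptional collection that generates the same category, and $\Ext^p(W_i',W_j')\cong\Ext^p(W_i,W_j)$ for all $i,j,p$.

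\begin{prop}\label{prop:glue}
Suppose that $D_0,D_1,\dots,D_m$ have positive collections. Then $\TT_0$ has a full strong exceptional collection of vector bundles, such that $\Psi_\alpha W$ is a sheaf for each member $W$ and each $\alpha\geq0$.
\end{prop}
\begin{proof}
We first construct the collection, and then show that its members are locally free.

\medskip\noindent\textbf{Construction of the collection.}
We prove by descending induction on $\alpha$ that $\TT_\alpha$ has a full strong exceptional collection whose members $W$ satisfy:
\begin{enumerate}
\item[(a)] $W$ is an iterated extension of objects $\Phi_\beta T$, with $\beta\geq\alpha$ and $T$ a vector bundle on $D_\beta$;
\item[(b)] $\Psi_\beta W$ is a sheaf for all $\beta\geq\alpha$.
\end{enumerate}

\noindent\underline{Base step.} For $\alpha=m+1$ take the empty collection.

\noindent\underline{Inductive step.} Let $(W_1,\dots,W_s)$ be the collection in $\TT_{\alpha+1}$. By (a) and Proposition~\ref{prop:sod}, we have $\Psi_\alpha W_j=\FF_j[-1]$ for coherent sheaves $\FF_j$ on $D_\alpha$. Let $(V_1=\OO,V_2,\dots,V_r)$ be a positive collection on $D_\alpha$. It gives exact sequences of vector bundles
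\begin{equation}\label{eq:syz}
0\to S_i\to H^0(V_i)\otimes\OO\to V_i\to0,
\end{equation}
and $H^p(V_i)=\Ext^p(V_1,V_i)=0$ for $p>0$.

By Serre's theorems there is a line bundle $L$ on $D_\alpha$, a large negative power of an ample one, such that the sheaves $\FF_j'=\FF_j\otimes L^{-1}$ are globally generated and
\begin{equation}\label{eq:serre}
H^p(V_i\otimes\FF_j')=0\quad(p>0),\qquad H^1(S_i\otimes\FF_j')=0
\end{equation}
for all $i,j$. Put $P_i=\Phi_\alpha(V_i^\vee\otimes L)$ and $P=P_1=\Phi_\alpha L$. Duality is an anti-equivalence, so $(P_r,\dots,P_2,P)$ is a full strong exceptional collection in $\Phi_\alpha\DD(D_\alpha)$. Followed by $W_1,\dots,W_s$, it is a full exceptional collection in $\TT_\alpha$.

By adjunction $\Ext^p(P,W_j)=H^{p-1}(\FF_j')$. This vanishes for $p\neq1$, by \eqref{eq:serre} with $i=1$. Write $H_j=H^0(\FF_j')$. The mutation $W_j'$ of $W_j$ through $P$ then sits in a triangle
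\begin{equation}\label{eq:tri}
W_j\to W_j'\to H_j\otimes P\to W_j[1],
\end{equation}
and we obtain the full exceptional collection
\begin{equation}\label{eq:new}
(P_r,\dots,P_2,\ W_1',\dots,W_s',\ P)
\end{equation}
in $\TT_\alpha$. It satisfies (a).

Applying $\Psi_\alpha$ to the last arrow of \eqref{eq:tri} gives the evaluation map $H_j\otimes L\to\FF_j$, which is surjective. So $\Psi_\alpha W_j'$ is its kernel, a sheaf $\KK_j$. Also $\Psi_\alpha P_i=V_i^\vee\otimes L$. For $\beta>\alpha$ we have $\Psi_\beta P_i=0$ and hence $\Psi_\beta W_j'\cong\Psi_\beta W_j$. This proves (b).

It remains to see that \eqref{eq:new} is strong. There is nothing to check among the $P_i$, or among the $W_j'$. Since $\Ext^p(W_j,P)=0$ for all $p$, the triangle \eqref{eq:tri} gives $\Ext^p(W_j',P)\cong H_j^*\otimes\Ext^p(P,P)$, which vanishes for $p\neq0$. Finally
\[
\Ext^p(P_i,W_j')=H^p(V_i\otimes L^{-1}\otimes\KK_j),
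\]
and we compute this from the exact sequence
\[
0\to V_i\otimes L^{-1}\otimes\KK_j\to H_j\otimes V_i\to V_i\otimes\FF_j'\to0.
\]
The last two terms have no higher cohomology. The map between their global sections is the multiplication $H^0(\FF_j')\otimes H^0(V_i)\to H^0(V_i\otimes\FF_j')$. It is surjective, as one sees by tensoring \eqref{eq:syz} with $\FF_j'$ and using \eqref{eq:serre}. Hence $\Ext^p(P_i,W_j')=0$ for $p\neq0$.

\medskip\noindent\textbf{The members are vector bundles.}
Consider the last step, $\alpha=0$. The $P_i$ are vector bundles by the definition of $\Phi_0$. By (a), the object $\mathcal Q=W_j[1]$ is a sheaf, and it is an iterated extension of sheaves $j_{\beta*}\pi_\beta^*T$. Each of these sheaves has three properties: its local projective dimension is at most one, its $R^1\pi_*$ vanishes, and it is a quotient of the pullback of its direct image under $\pi$. Taken together these properties pass to extensions, so they hold for $\mathcal Q$.

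The support of $\mathcal Q$ does not meet $\sigma$, so $\FF_j=\pi_*\mathcal Q$. The last arrow of \eqref{eq:tri} is the composition of the two surjections
\[
H_j\otimes\pi^*L\otimes\OO(\sigma)\to\pi^*\FF_j\otimes\OO(\sigma)\to\mathcal Q.
\]
Thus $W_j'$ is the kernel of a surjection from a vector bundle onto a sheaf of local projective dimension at most one. It is therefore locally free.
\end{proof}

The condition on $\Psi_\alpha W$ is what allows us to recover positivity.

\begin{lemma}\label{lem:gen}
Let $W$ be a vector bundle on $C$ such that $\Psi_\alpha W$ is a sheaf for all $\alpha\geq0$. Then $R^1\pi_*W=0$ and $\pi^*\pi_*W\to W$ is surjective.
\end{lemma}
\begin{proof}
Let $y\in D_\alpha$. The fibres of $\pi_\alpha$ are curves, so $R^1\pi_{\alpha*}$ commutes with base change. Hence $W\otimes\Lambda_\alpha$ has no $H^1$ on $\pi_\alpha^{-1}(y)$. The same is then true for its quotient obtained by restricting to $R_\alpha\cong\PP^1$. As $\Lambda_\alpha$ has degree $-1$ there, $W|_{R_\alpha}$ is a sum of line bundles of nonnegative degree. By Lemma~\ref{lem:geom}(2), this holds on every component of the fibre $C_y=\pi^{-1}(y)$.

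Fix a component $R$ of the tree $C_y$. The kernel of $W|_{C_y}\to W|_R$ is an iterated extension of the sheaves $W|_{R'}(-x_{R'})$, where $R'$ runs over the other components and $x_{R'}$ is the node of $R'$ in the direction of $R$. These sheaves have no $H^1$. So $H^1(C_y,W)=0$, and every section of $W|_R$ extends to $C_y$. Since $R$ is arbitrary, $W|_{C_y}$ is globally generated. The lemma follows from cohomology and base change.
\end{proof}

\begin{thm}\label{thm:tower}
Let $C\to Y$ be a tree tower. If $Y$ and $D_1,\dots,D_m$ have positive collections, then so does $C$.
\end{thm}
\begin{proof}
Let $(W_1,\dots,W_s)$ be the collection of Proposition~\ref{prop:glue}, and let $(V_1=\OO,\dots,V_r)$ be a positive collection on $Y$. Choose a line bundle $A$ on $Y$ so ample that every $\pi_*W_j\otimes A$ is globally generated and every $V_i^\vee\otimes\pi_*W_j\otimes A$ has no higher cohomology. Consider
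\[
(\pi^*V_1,\dots,\pi^*V_r,\ W_1\otimes\pi^*A,\dots,W_s\otimes\pi^*A).
\]
Tensoring by $\pi^*A$ preserves $\pi^*\DD(Y)$, so by \eqref{eq:sod} this is a full exceptional collection. By Lemma~\ref{lem:gen},
\[
\Ext^p(\pi^*V_i,W_j\otimes\pi^*A)=H^p(Y,V_i^\vee\otimes\pi_*W_j\otimes A),
\]
which vanishes for $p\neq0$. Hence the collection is strong. By the same lemma $W_j\otimes\pi^*A$ is a quotient of $\pi^*(\pi_*W_j\otimes A)$, so it is globally generated. The $\pi^*V_i$ are globally generated as well, and $\pi^*V_1=\OO_C$.
\end{proof}

\begin{thm}\label{thm:main}
If $\GG$ is a supersolvable building set, then $Y_\GG$ has a positive collection. In particular this holds for the maximal model of every supersolvable hyperplane arrangement, and for the minimal model of every irreducible one.
\end{thm}
\begin{proof}
We argue by induction on $d=\dim U$.

\noindent\underline{Base step.} If $d=1$ the model is a point, and $(\OO)$ is positive.

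\noindent\underline{Inductive step.} By Proposition~\ref{prop:tower}, $Y_\GG$ is the top of a tree tower over $Y_{\GG'}$, and each $D_\alpha$ has the form $Y_{\GG'|_G}\times Y_{\GG'/G}$. By Lemma~\ref{lem:minors}, the building sets $\GG'$, $\GG'|_G$ and $\GG'/G$ are supersolvable. They live in spaces of dimension less than $d$, so their models have positive collections. The external products of the members of two positive collections, in lexicographic order, form a positive collection on the product, by the K\"unneth formula. So Theorem~\ref{thm:tower} applies.

The last sentence of the statement follows from Lemma~\ref{lem:arr}.
\end{proof}

\begin{exam}[Example~\ref{ex:run}, continued]
On $\Mbar_{0,5}$ let $h$ be the class of a line of $\PP^2$, and put $e_0=\sigma$ and $e_\alpha=E_\alpha$. A fibre of $\pi$ has class $h-e_0$. Use the collection $(\OO,\OO(1))$ on the base. In the step $\alpha=0$ we may take $L=\OO$, and the objects $\OO_{E_\alpha}[-1]$ mutate to $\OO(e_0-e_\alpha)$. In Theorem~\ref{thm:tower} we may take $A=\OO(2)$. The result is
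\[
\OO,\quad \OO(h-e_0),\quad \OO(h),\quad \OO(2h-e_0-e_\alpha)\ (\alpha=1,2,3),\quad \OO(2h-e_0).
\]
\end{exam}

\begin{rmk}
Theorem~\ref{thm:main} covers the minimal and maximal models of types $A_n$, $B_n$ and $G(k,1,n)$. It does not cover arrangements that are not supersolvable, such as $D_n$ for $n\geq4$. The construction depends on the flag $(M_i)$, so we do not claim any $S_n$-invariance on $\Mbar_{0,n}$. We also leave open whether the members can be chosen to be line bundles.
\end{rmk}

\section{The case of root systems of type \texorpdfstring{$A$}{A}}\label{sec:typeA}

\subsection{The moduli space and the labels of its collection}
Example~\ref{ex:run}, Theorem~\ref{thm:main} and Bondal's theorem~\cite{Bo} give the result announced in the Introduction.

\begin{cor}\label{cor:M0n}
For every $n\geq3$, the space $\Mbar_{0,n}$ has a full strong exceptional collection of globally generated vector bundles. In particular $\DD(\Mbar_{0,n})$ is equivalent to the bounded derived category of finite-dimensional representations of a finite acyclic quiver with relations.
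\end{cor}

The vertices of this quiver carry the same labels as the monomial basis of the cohomology. An \emph{admissible forest} on a finite set $I$ is a forest of rooted trees with leaf set $I$, in which each internal vertex has some number $k\geq3$ of children and a label in $\{1,\dots,k-2\}$. Isolated leaves are allowed. Let $\For(I)$ be the set of these forests. It indexes a basis of $H^*(\Mbar_{0,|I|+1})$, see~\cite{Yu,Ga}. For $S\subseteq[n]$, let $[n]/S$ be the set obtained by collapsing $S$ to one element.

\begin{prop}
For $n\geq2$ there is a bijection
\[
\For([n+1])\ \cong\ \For([n])\ \sqcup\bigsqcup_{S\subseteq[n],\ |S|\geq2}\For(S)\times\For([n]/S).
\]
It labels the members of the collection on $\Mbar_{0,n+2}$ by $\For([n+1])$.
\end{prop}
\begin{proof}
If the leaf $n+1$ is isolated, delete it. Otherwise we cut at its parent $v$, as in the first step of the inverse bijection in~\cite[Section~5]{GPS}. Let $i$ be the label of $v$, and let $S\cup\{n+1\}$ be the set of leaves below $v$. Collapsing the subtree at $v$ to a leaf gives an element of $\For([n]/S)$. Now delete $n+1$ from that subtree. If $i=1$, delete $v$ too; this leaves an admissible forest on $S$ with at least two trees. If $i\geq2$, relabel $v$ by $i-1$; this leaves an admissible forest on $S$ with one tree. Both operations are reversible, so we have the bijection.

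In \eqref{eq:sod}, the term $\For([n])$ corresponds to $\pi^*\DD(Y)$, the term $S=[n]$ to $\Phi_0\DD(Y)$, and any other $S$ to the block with $F_\alpha=B_{S\cup\{n+1\}}$. Each member of our collection is obtained, by twists and mutations, from exactly one member of the collection used on one of these blocks. So the labels are defined by induction, starting from the point $\Mbar_{0,3}$ and the unique admissible forest on two leaves.
\end{proof}

\subsection{The toric models of chordal graphs}
Let $T=(\CC^*)^n/\CC^*$ and let $X$ be the permutohedral variety, the toric variety of the Weyl chambers of type $A_{n-1}$. For $I\subseteq[n]$ let $K_I\subset X$ be the closure of the subtorus on which the coordinates indexed by $I$ are equal. A graph $\Gamma$ on $[n]$ defines the toric arrangement of the hypersurfaces $t_i=t_j$, one for each edge $ij$. Call $I$ \emph{connected} if $|I|\geq2$ and the induced subgraph on $I$ is connected. The toric wonderful model $Y^T(\Gamma)$ of~\cite{DG} is the closure of the complement of the arrangement in $\prod_{I\text{ connected}}\Bl_{K_I}X$.

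For the complete graph, $Y^T(\Gamma)$ is identified with a linear model in~\cite{GPS}, and the same authors later extended this to other graphs. We include the short argument that we need.

\begin{cor}
If $\Gamma$ is chordal, then $Y^T(\Gamma)$ has a positive collection.
\end{cor}
\begin{proof}
Let $U$ have basis $x_1,\dots,x_n$, let $Q_I$ be the span of the $x_i$ with $i\in I$, and put
\[
\GG=\{Q_I\mid I\neq\emptyset\}\cup\{B_I\mid I\text{ connected}\}.
\]
A sum of elements of $\GG$ has the form $Q_I\oplus B_{J_1}\oplus\dots\oplus B_{J_k}$, where the index sets are disjoint and the $J_s$ are connected. Any element of $\GG$ contained in this sum lies in one of the summands. So $\GG$ is building.

The model of the $Q_I$ alone is $X$. The toric morphism $p_{Q_I}\colon X\to\PP(Q_I^*)$ is smooth over the open torus, and $K_I$ is its fibre over the point $[1:\dots:1]$. This point is the zero locus of $B_I$. Hence $\Bl_{K_I}X$ is the closure of the graph of $p_{B_I}\colon X\dashrightarrow\PP(B_I^*)$, and $Y^T(\Gamma)\cong Y_\GG$.

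Since $\Gamma$ is chordal, we may number its vertices so that the smaller neighbours of each vertex form a clique. Deleting the largest vertex of a connected set then leaves a connected set or a single vertex. Take $M_k=Q_{[k]}$. The equalities $Q_I\cap M_k=Q_{I\cap[k]}$ and $B_I\cap M_k=B_{I\cap[k]}$ give (S1). Two elements of $\GG$ contained in $M_k$ but not in $M_{k-1}$ have index sets $I,J$ that both contain $k$. Their sum is $Q_{I\cup J}$ or $B_{I\cup J}$, which gives (S2). So Theorem~\ref{thm:main} applies.
\end{proof}

\end{document}
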